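\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\NP}{\mathrm{NP}}

\title{Sublogarithmic Approximation and Hardness for the\\ Traveling Salesman Problem with Convex Neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ regions in the plane, the traveling salesman problem with neighborhoods asks for a shortest tour that meets all of them. For convex regions of arbitrary sizes and with arbitrary overlaps, the best published approximation ratio is $O(\log n)$. It dates from 1995, and nothing better has been published even for line segments.

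We introduce the notion of \emph{clearance-stability}. Given a curve called the base, a segment is stable if each of its two halves can be turned by a small angle without touching the base. We show that all unstable segments can be visited at little cost, and that the stable ones can be rounded to few rays. This yields an $O(\log\log n)$-approximation for arbitrary segments, and an $O(k\log\log n)$-approximation for convex polygons with at most $k$ vertices. A variant of the notion yields an $O(\sqrt{\log n})$-approximation for all convex polygons.

We also show that convex regions admit no constant-factor approximation unless $\mathrm P=\NP$. For convex $k$-gons it is NP-hard to achieve a ratio of $\Omega(k)$, with a suitably small constant. For general convex polygons the ratio is at least a fixed power of $\log n$, unless NP has quasi-polynomial algorithms.
\end{abstract}

\section{Introduction}

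Most algorithms for continuous geometric problems begin by making the problem finite. What is lost in this step often decides the approximation ratio. In this work we study that loss for the \emph{traveling salesman problem with neighborhoods} (TSPN). The input is a family of $n$ regions in the plane. A \emph{tour} is a closed polygonal curve that meets every region, and $\opt$ denotes the length of a shortest tour.

\paragraph*{Motivation.}
Constant-factor approximations are known if the regions are disjoint, if they have similar sizes, or if they are disks. Dumitrescu and T\'oth~\cite{DT} observe that disks are the first class of convex bodies with unrestricted sizes and overlaps that has such an algorithm. They also point out that it is not understood which classes have one. This leaves two basic questions. Is convexity enough for a constant ratio? If it is not, does convexity help at all?

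\paragraph*{Related work.}
TSPN was introduced by Arkin and Hassin~\cite{AH}. Mata and Mitchell~\cite{MM} gave an $O(\log n)$-approximation for connected regions, and faster algorithms with the same ratio followed~\cite{GL,EFS}. To our knowledge, this is still the best published ratio for convex regions, and even for arbitrary segments.

Constant ratios are known for connected regions of comparable diameter~\cite{DM}, for disjoint fat convex regions~\cite{BGK}, for disjoint connected regions~\cite{Mitchell}, and for arbitrary disks~\cite{DT}. Recently, approximation schemes were found for unit disks and unit squares~\cite{BCL}, and for parallel segments of similar length~\cite{GS}.

Let us turn to lower bounds. Elbassioni, Fishkin and Sitters~\cite{EFS} showed that TSPN is APX-hard for segments. Safra and Schwartz~\cite{SS} ruled out ratios below $2$ for connected regions, and all constant ratios for disconnected regions. We know of no published superconstant lower bound for convex regions.

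\paragraph*{Contribution.}
We answer both questions. Convexity does not give a constant ratio, but it does give a ratio far below $\log n$. Throughout, the regions are convex polygons with rational vertices, and points and segments count as polygons. The algorithms run on a real RAM and solve rational linear programs.

\paragraph*{Clearance-stability.}
Our starting point is the work of Hengeveld and Miltzow~\cite{HM} on the art gallery problem. They discretize a polygon by rays with angular spacing $\delta$. Their candidates are whole faces, which become smaller near the obstacles. They show that a candidate with slightly enhanced vision can replace any point of its face. The rounding is harmless if the polygon is \emph{vision-stable}, which means that enhancing and diminishing vision by the angle $\delta$ lead to the same optimum. In their setting, stability has to be assumed.

We carry this idea over to tours, where stability can be paid for. We first compute a short curve, the base, that comes reasonably close to every region. The base plays the role of the obstacles. An angular error matters only for a segment that passes very close to the base, far from its own endpoints. We show that all such segments can be visited at total cost $O(\opt)$, for an angle $\delta$ of order $1/\log^2 n$.

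\paragraph*{Segments and polygons with few vertices.}
Each remaining segment can be rounded to one of polylogarithmically many rays per starting cell. Randomized rounding of a linear program then has to beat only a polylogarithmic number of bad events per cell.

\begin{restatable}[Segments and $k$-Gons]{theorem}{ThmSegments}\label{thm:segments}
TSPN for convex polygons with at most $k$ vertices has a deterministic polynomial-time $O(k\log\log n)$-approximation. In particular, TSPN for arbitrary line segments has an $O(\log\log n)$-approximation.
\end{restatable}

\paragraph*{General convex regions.}
A convex region with many vertices may come close to the base in many places. We visit all regions that do so in two distant places. The cost of this step is controlled by the traveling salesman theorem of Jones~\cite{Jones}. What remains is a covering problem on a tree.

\begin{restatable}[Convex Regions]{theorem}{ThmConvex}\label{thm:convex}
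TSPN for arbitrary convex polygons has a deterministic polynomial-time $O(\sqrt{\log n})$-approximation.
\end{restatable}

\paragraph*{Hardness.}
The regions that are unstable in this sense are also the source of hardness. We place them in shallow valleys of a terrain, on many scales at once.

\begin{restatable}[Hardness]{theorem}{ThmHard}\label{thm:hard}
There is a constant $c>0$ with the following properties.
\begin{enumerate}
\item[(a)] For every sufficiently large fixed $k$, it is NP-hard to approximate TSPN for convex polygons with at most $k$ vertices within a factor $ck$.
\item[(b)] TSPN for convex polygons has no polynomial-time $(\log n)^c$-approximation, unless $\NP\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}})$.
\end{enumerate}
\end{restatable}

Thus, for fixed $k$, the ratio in Theorem~\ref{thm:segments} is optimal up to a factor $O(\log\log n)$. For general convex polygons, the best possible ratio is $(\log n)^{\Theta(1)}$ under the assumption in~(b).

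\paragraph*{Future research.}
We leave two gaps open.
\begin{itemize}
\item Do segments admit a constant-factor approximation? Theorem~\ref{thm:hard} says nothing about small~$k$.
\item What is the right exponent of $\log n$ for convex regions? We show only that it lies between a positive constant and $1/2$.
\end{itemize}

\section{Clearance-Stability}\label{sec:stability}

In this section we construct the base and the candidates. Then we define two notions of stability and show that both can be enforced.

We write $|X|$ for the length of a curve or network $X$. By repeating regions we may assume $n\ge16$, and we put $\Lambda=\lceil\log_2 n\rceil$. A \emph{dyadic square} is a square $[is,(i+1)s]\times[js,(j+1)s]$, where $i,j$ are integers and $s$ is an integer power of two. Its side length is denoted by $s(Q)$, and $\lambda Q$ is the concentric square of side $\lambda s(Q)$. All constants in $O$-notation are absolute.

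\subsection{The Base}

We use the following result~\cite[Theorem~1]{DT}: for arbitrary disks in the plane, a tour of length at most a constant times the optimum can be computed deterministically in polynomial time. The use of a smallest square in the next proof is also taken from~\cite{DT}.

\begin{lemma}[Base]\label{lem:base}
In polynomial time we can find a point common to all regions, or else scale and translate the instance and compute a closed polygonal curve $B\subseteq S=[0,1]^2$ with the following properties. We have $\opt\ge2$, $\partial S\subseteq B$ and $|B|=O(\opt)$. Every region $R$ that avoids $B$ lies in $S$ and satisfies $\dist(R,B)\le\diam(R)$.
\end{lemma}

\begin{proof}
A smallest axis-parallel square that meets all regions can be found by linear programming. If it is a point, we are done. Otherwise we map it to $S$. The bounding box of a tour has sides of at most half the tour's length, so $\opt\ge2$. A region that avoids $\partial S$ lies in $S$.

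For each such region $R$, take the disk of radius $\diam(R)$ around one of its vertices. This disk contains $R$. Hence we can compute a closed curve of length $O(\opt)$ that meets all these disks. We project the curve to $S$, which increases neither its length nor its distance to any point of $S$. Finally, we join it to $\partial S$ by a doubled segment.
\end{proof}

We call $B$ the \emph{base}, and $d(p)=\dist(p,B)$ the \emph{clearance} of a point $p$. Our algorithms \emph{buy} segments that form a connected network together with $B$. Traversing this network twice gives a closed curve, so it suffices to bound the bought length. A region is \emph{unserved} as long as it avoids the network. Clearance always refers to $B$, not to the network.

We start by buying a shortest segment from $B$ to every region at distance less than $1/n$. This costs at most $1$. From now on, every unserved region $R$ satisfies
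\begin{equation}\label{eq:clear}
1/n\le d(p)\le 2\,\diam(R)\qquad\text{for all }p\in R.
\end{equation}
Since $|B|\ge4$, we also have the following bound for every $s\le2$:
\begin{equation}\label{eq:count}
\text{only $O(|B|/s)$ dyadic squares of side $s$ meet $B$.}
\end{equation}

\subsection{Cells and Fences}

A \emph{cell} is a dyadic square $Q$ whose center has clearance between $99s(Q)$ and $201s(Q)$. All points of a cell $Q$ have clearance between $98s(Q)$ and $202s(Q)$. Every point $p\notin B$ lies in a cell: take a dyadic square containing $p$ with side in $(d(p)/200,\,d(p)/100]$.

Cells and the next lemma are a version of the stratified grids in~\cite{Mitchell,DT}. They make sense for any compact set $B$, and we use this in Section~\ref{sec:hard}.

\begin{lemma}[Charging]\label{lem:charge}
If a polygonal curve $T$ meets $B$, then the cells that meet $T$ have total side length $O(|T|)$.
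\end{lemma}

\begin{proof}
Let $Q$ be such a cell, let $s=s(Q)$, and let $p\in T\cap Q$. As $T$ reaches $B$, it has a subarc of length $s$ that starts at $p$. We charge $Q$ to this subarc. Each point $z$ of the subarc is within distance $s$ of $Q$, and $97s\le d(z)\le203s$. Given $z$, this leaves at most two choices for $s$ and $O(1)$ choices for $Q$. So every part of $T$ is charged $O(1)$ times.
\end{proof}

If no region is unserved, the algorithms stop. Otherwise an optimal tour enters $S$, and we can join it to $B$ by a doubled segment of length at most $1$. We denote the resulting tour by $T^*$. It meets $B$, and $|T^*|\le2\,\opt$.

The \emph{fence} of a dyadic square $Q$ consists of the boundary of $3Q$ and a shortest segment from this boundary to $B$. It has length $O(s(Q)+\dist(Q,B))$. The fence is the enhanced version of $Q$: it serves every region that meets $3Q$ and has diameter more than $5s(Q)$, since such a region is connected and does not fit into $3Q$.

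\subsection{Stable Segments}

A segment $\seg$ with endpoints $a,b$ is \emph{$\delta$-stable} if each of its points $q$ satisfies
\[ d(q)\ge\delta\cdot\min\{|qa|,|qb|\}. \]
In other words, each half of the segment can be turned about its outer endpoint by an angle of about $\delta$ before it touches the base.

To enforce stability we need the planar case of Dudley's approximation theorem for convex bodies~\cite{Dudley}. We include a short proof.

\begin{lemma}\label{lem:kernel}
Let $\alpha$ be a polygonal arc of length at most $u$. We can compute a set $K\subseteq\alpha$ of $O(\Lambda)$ points such that every unit vector $v$ satisfies
\[\max_{z\in K}\langle v,z\rangle\ \ge\ \max_{z\in\alpha}\langle v,z\rangle-u/\Lambda^2 .\]
\end{lemma}

\begin{proof}
If $\alpha$ lies on a line, its two extreme points suffice. Otherwise the convex hull of $\alpha$ is a polygon of perimeter at most $2u$, and its vertices lie on $\alpha$. Choose $O(\Lambda)$ directions such that every unit vector is within angle $1/\Lambda$ of one of them. Put $O(\Lambda)$ marks on the hull boundary such that every unmarked boundary arc has length at most $u/\Lambda$. Let $K$ consist of the vertices that are extreme in a chosen direction, and of the endpoints of the edges that carry a mark.

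Let $z\notin K$ be a vertex that is extreme for $v$. Turn $v$ towards the nearest chosen direction. The extreme vertex walks along the boundary, and at some moment it first reaches a vertex $z'\in K$. This vertex is extreme for a unit vector $v'$ with $|v-v'|\le1/\Lambda$. Each edge of the walk has an endpoint outside $K$, so it carries no mark. Hence $|zz'|\le u/\Lambda$, and
$\langle v,z-z'\rangle\le\langle v-v',z-z'\rangle\le u/\Lambda^2$.
\end{proof}

\begin{lemma}[Buying Stability]\label{lem:stable}
Let $\delta=1/(2\Lambda^2)$. In polynomial time and at cost $O(|B|)$, we can ensure that every edge of every unserved region is $\delta$-stable.
\end{lemma}

\begin{proof}
For every power of two $u\in[1/(2n),1]$, cut $B$ into $O(|B|/u)$ arcs of length at most $u/4$. Apply Lemma~\ref{lem:kernel} with parameter $u$ to each arc. Around each resulting point, buy the boundary of the axis-parallel square of side $4u/\Lambda^2$, together with a segment to its center. This costs $O(u/\Lambda)$ per arc. There are $O(\Lambda)$ values of $u$, so the total is $O(|B|)$.

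Let $ab$ be an edge of a region that is still unserved. Let $q$ be a point on it, and let $t=\min\{|qa|,|qb|\}$. Suppose that $d(q)<\delta t$. Then $t>1/n$ by~\eqref{eq:clear}. Take the power of two $u\in(t/2,t]$, so that $d(q)<u/\Lambda^2$. Let $\alpha$ be an arc at scale $u$ that contains a base point nearest to $q$.

The arc $\alpha$ lies within distance $u/2$ of $q$. Within that distance, the line $\ell$ through $a$ and $b$ coincides with the edge, and the edge avoids $B$. Hence $\alpha$ lies on one side of $\ell$. We apply Lemma~\ref{lem:kernel} to the normal that points from this side towards $\ell$. It gives a chosen point $z\in\alpha$ within distance $2u/\Lambda^2$ of $\ell$.

The projection of $z$ to $\ell$ is within distance $u/2$ of $q$, so it lies on the edge. Thus the edge meets the square around $z$. The edge has length at least $2u$ and does not fit into this square. So it meets the bought boundary, a contradiction.
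\end{proof}

\subsection{Pointed Regions}

A region $R$ is \emph{$\gamma$-pointed} if all $p,q\in R$ satisfy
\[\max\{d(p),d(q)\}\ge\gamma\,|pq|.\]
Such a region comes close to the base in at most one place, and it moves away from there at an angle of at least about $\gamma$.

Let $\omega(X)$ be the width of a narrowest strip that contains $X$, with $\omega(\emptyset)=0$. We use the following theorem of Jones~\cite{Jones}. Every rectifiable curve $B$ in the plane satisfies
\begin{equation}\label{eq:jones}
\sum_{Q}\frac{\omega(B\cap3Q)^2}{s(Q)}=O(|B|),
\end{equation}
where the sum is over all dyadic squares.

\begin{lemma}[Buying Pointedness]\label{lem:pointed}
Let $\gamma=1/(100\sqrt\Lambda)$. In polynomial time and at cost $O(\sqrt\Lambda\,|B|)$, we can ensure that every unserved region is $\gamma$-pointed.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the set of dyadic squares $Q$ with side in $[1/n,2]$ for which $3Q$ meets $B$. For $Q\in\mathcal Q$, write $s=s(Q)$ and $b(Q)=\omega(B\cap17Q)$. We call $Q$ \emph{wide} if $b(Q)>s/100$, and \emph{flat} otherwise.

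For a wide square, we buy the grid of spacing $s/4$ in $3Q$. This grid meets $B$, or can be joined to it by a segment of length at most $s$. The cost is $O(s)$.

For a flat square, take a narrowest strip containing $B\cap17Q$. We describe the case that the strip makes an angle of at most $45^\circ$ with the horizontal. In the other case we exchange the coordinates. Widen the strip by $\gamma s$ on both sides. Let $x_Q$ be the abscissa of the center of $Q$. We buy the intersections of the widened strip with the vertical lines $x=x_Q+is/8$ for $|i|\le12$, and call them \emph{cuts}. We also buy a shortest segment from each cut to $B$. Each cut has length $O(b(Q)+\gamma s)$. Each connection has length $O(s)$, because the strip contains a point of $B\cap 3Q$.

Let $p,q$ be points of an unserved region with $\max\{d(p),d(q)\}<\gamma|pq|$. Take the power of two $s$ with $s/2<|pq|\le s$, and a dyadic square $Q\ni p$ of side $s$. By~\eqref{eq:clear} we have $Q\in\mathcal Q$. The segment $pq$ lies in $3Q$, and by convexity it lies in the region. If $Q$ is wide, the segment is too long to avoid the grid. If $Q$ is flat, then $p$ and $q$ lie in the widened strip, whose width is at most $3s/100$. So their abscissas differ by more than $s/4$, and the segment meets a cut. Both cases contradict that the region is unserved.

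It remains to bound the cost. By~\eqref{eq:count} we have $\sum_{Q\in\mathcal Q}s(Q)=O(\Lambda|B|)$. If $\hat Q$ is the dyadic square of side $8s(Q)$ that contains $Q$, then $17Q\subseteq3\hat Q$. So~\eqref{eq:jones} gives $\sum_{Q\in\mathcal Q}b(Q)^2/s(Q)=O(|B|)$. The Cauchy--Schwarz inequality yields
\[\sum_{Q\in\mathcal Q}\bigl(b(Q)+\gamma s(Q)\bigr)=O(\sqrt\Lambda\,|B|).\]
This pays for the wide squares and for all cuts. The following claim pays for the connections.

\begin{claim}\label{clm:uturn}
The flat squares that have a cut disjoint from $B$ have total side length $O(|B|)$.
\end{claim}

Let $Q$ be such a square, with its strip oriented as above. Consider the slab $|x-x_Q|\le3s$. Let $\alpha$ be a maximal subarc of $B$ that stays in the slab and contains a point of $3Q$. The intersection of the strip and the slab lies in the interior of $17Q$. Hence $\alpha$ cannot leave $17Q$, and it stays in the strip. Since $B$ contains $\partial S$, the arc $\alpha$ is not all of $B$. So both of its ends lie on the boundary of the slab. If they were on different sides, $\alpha$ would meet every cut. By symmetry, assume that both lie on the left side $x=x_Q-3s$.

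View the abscissa $x$ as a function on the parameter circle of $B$. For $\lambda\ge\min x$, the \emph{top} of a component of $\{x>\lambda\}$ is its vertex with the largest abscissa. Ties are broken by a fixed order of the vertices. For a vertex $z$, let $\pi(z)$ be the measure of the set of those $\lambda$ for which $z$ is a top. Each component has two ends at level $\lambda$. So the integral of the number of components over $\lambda$ is at most the total variation of $x$, and
\[\sum_z\pi(z)\le|B|.\]

Now let $z$ be the vertex of $\alpha$ with the largest abscissa, with the same tie-breaking. Its abscissa is at least $x_Q-3s/2$. For each $\lambda\in(x_Q-3s,\,x_Q-3s/2)$, the component of $z$ is contained in $\alpha$, and $z$ is its top. Hence $s\le\pi(z)$. As $z\in17Q$, the vertex $z$ arises from $O(1)$ squares of each side length. These squares have total side length $O(\pi(z))$. Summing over $z$ proves the claim, and thus the lemma.
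\end{proof}

\section{Ray-Rounding Algorithm}\label{sec:rays}

This section proves our first result.

\ThmSegments*

\paragraph*{Description of the algorithm.}
We compute the base and apply Lemma~\ref{lem:stable}. The \emph{candidates} are the cells that meet an unserved region. By~\eqref{eq:clear} they have side $\Omega(1/n)$, so there are $O(n^2)$ of them. We solve the linear program
\[
\text{minimize }\sum_Q s(Q)\,y_Q\quad\text{subject to}\quad y\ge0,\quad
\sum_{Q\text{ meets an edge of }R}y_Q\ge1\ \text{ for all unserved }R .
\]
We split each edge of an unserved region at its midpoint into two \emph{half-edges}. For each unserved region we choose a half-edge such that the cells meeting it have total $y$-value at least $1/(2k)$.

Next we round the chosen half-edges. Write a half-edge as $\sigma(t)=a+te$ for $0\le t\le\ell$, where $a$ is a vertex of the region and $e$ is a unit vector. Note that $\ell\le1$. Let $h=h(\sigma)$ be the power of two with $h\le\min_t d(\sigma(t))<2h$. By stability,
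\begin{equation}\label{eq:cone}
d(\sigma(t))\ge\max\{h,\delta t\}\qquad\text{for all }t\in[0,\ell].
\end{equation}
Let $\kappa=2^{-10}$. The \emph{type} of $\sigma$ consists of four items.
\begin{itemize}
\item The number $h$.
\item A dyadic square of side $\kappa h$ that contains $a$.
\item The class of $e$ in a fixed partition of the unit circle into $O(1/\delta)$ sets of diameter at most $\kappa\delta$.
\item The interval that contains $\ell$, in the partition of $[0,\infty)$ with breakpoints $\kappa h(1+\kappa\delta)^i$, $i\ge0$.
\end{itemize}
For every type that occurs among the chosen half-edges, we pick one of them as the \emph{representative}.

Let $m=\lceil10\ln\Lambda\rceil$. We sample each candidate $Q$ independently with probability $\min\{1,2km\,y_Q\}$. A representative is \emph{missed} if it meets no sampled cell. For each missed representative, we add a cell that contains a point of minimum clearance on it. We buy the fences of all sampled and added cells.

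\paragraph*{Correctness.}
We first show that an enhanced cell makes up for the rounding.

\begin{lemma}[Replacement]\label{lem:replace}
Let $\sigma$ and $\sigma'$ be half-edges of the same type. If a cell $Q$ meets $\sigma$, then the fence of $Q$ serves the region of $\sigma'$.
\end{lemma}

\begin{proof}
Let $p=\sigma(t)\in Q$ and $s=s(Q)$. Write $\sigma'(t)=a'+te'$ for $0\le t\le\ell'$. Put $t'=\min\{t,\ell'\}$ and $p'=\sigma'(t')$.

If $t>\ell'$, then $t$ lies between $\ell'$ and $\ell$, and thus in the same interval as both. In all cases, therefore, $t-t'\le\kappa\max\{h,\delta t\}$. Using~\eqref{eq:cone} we get
\[
|pp'|\le|aa'|+t\,|e-e'|+(t-t')\le(\sqrt2+2)\,\kappa\,d(p)\le d(p)/202\le s .
\]
Hence $p'\in3Q$ and $d(p')\ge97s$. By~\eqref{eq:clear}, the region of $\sigma'$ has diameter more than $5s$. So the fence serves it.
\end{proof}

Every representative meets a sampled or added cell. Hence all regions are served in the end.

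\paragraph*{Cost.}
The tour $T^*$ meets $B$, which is disjoint from the unserved regions. So $T^*$ meets an edge of every unserved region. The candidates that meet $T^*$ thus form a feasible solution of the linear program. By Lemma~\ref{lem:charge}, its optimum is $O(\opt)$. The fence of a cell $Q$ has length $O(s(Q))$. Hence the sampled fences have expected length $O(km\cdot\opt)$.

\begin{lemma}[Few Types]\label{lem:types}
The sum of $h(\sigma)$ over all representatives $\sigma$ is $O(\Lambda^{10}|B|)$.
\end{lemma}

\begin{proof}
We have $1/(2n)<h\le1$, so there are $O(\Lambda)$ values of $h$. Fix one of them. A half-edge with this value has a point $\sigma(t)$ of clearance less than $2h$. By~\eqref{eq:cone}, this point has $t<2h/\delta$. So $a$ lies within distance $4h/\delta$ of $B$.

By~\eqref{eq:count}, there are $O(\delta^{-2}|B|/h)$ choices for the square containing $a$. There are $O(1/\delta)$ choices for the direction and $O(\Lambda/\delta)$ choices for the length. This gives $O(\Lambda^9|B|/h)$ types. It remains to multiply by $h$ and to sum over the values of $h$.
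\end{proof}

The cells that meet a representative $\sigma$ have total $y$-value at least $1/(2k)$. So $\sigma$ is missed with probability at most $e^{-m}\le\Lambda^{-10}$. In that case we pay $O(h(\sigma))$. By Lemma~\ref{lem:types}, the added fences have expected length $O(|B|)$. In total, we buy length $O(k\log\log n)\cdot\opt$ in expectation.

We have bounded the cost of the fences by a constant times
\[\sum_{Q\text{ sampled}}s(Q)+\sum_{\sigma\text{ missed}}h(\sigma).\]
The expectation of this quantity can be computed exactly after any set of sampling decisions has been fixed. So the method of conditional expectations makes the algorithm deterministic. This proves Theorem~\ref{thm:segments}. \hfill\qed

\section{Fence-Tree Algorithm}\label{sec:convex}

We now remove the dependence on the number of vertices.

\ThmConvex*

\paragraph*{Description of the algorithm.}
We compute the base and apply Lemma~\ref{lem:pointed}. For each unserved region $R$, let $p_R\in R$ be a point of minimum clearance. Fix a path from the root of the quadtree of $S$ whose squares all contain $p_R$. The \emph{chain} of $R$ consists of the squares on this path with side between $d(p_R)/200$ and $\diam(R)/50$. By~\eqref{eq:clear} the chain is not empty, and its squares have side at least $1/(200n)$.

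We select a set of squares from the chains that contains a square of every chain and has minimum total side length. Then we buy the fences of the selected squares.

The selection is computed by dynamic programming on the quadtree. A state consists of a square $Q$ and of its nearest selected proper ancestor, if there is one. Its value is the least side length needed in the subtree of $Q$ for the chains whose lowest square lies in this subtree. We try both decisions for $Q$. A decision is allowed if every chain with lowest square $Q$ contains the nearest selected square at or above $Q$. Once the decision is made, the four children are independent. There are polynomially many states.

\paragraph*{Correctness.}
Let $Q$ be a square in the chain of $R$. It meets $R$, and $\diam(R)\ge50s(Q)$. So its fence serves $R$. As $\dist(Q,B)\le200s(Q)$, the fence has length $O(s(Q))$.

\paragraph*{Cost.}
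We exhibit a cheap selection. For every cell $Q$ that meets $T^*$, take all dyadic squares $Q'$ with
\[ s(Q)/4\le s(Q')\le5s(Q)/\gamma\qquad\text{and}\qquad\dist(Q',Q)\le100\,s(Q'). \]
There are $O(1)$ such squares of each side length, so their total side length is $O(s(Q)/\gamma)$. By Lemma~\ref{lem:charge}, the sum over all $Q$ is $O(\opt/\gamma)$.

We check that every chain contains one of these squares. Let $R$ be unserved, let $q\in T^*\cap R$, and let $Q$ be a cell that contains $q$. Put
\[\rho=\max\{|p_Rq|,\ d(q)/2\}.\]
By~\eqref{eq:clear} we have $\rho\le\diam(R)$. Since $R$ is $\gamma$-pointed and $d(p_R)\le d(q)$, we have $|p_Rq|\le d(q)/\gamma$. Hence $49s(Q)\le\rho\le202s(Q)/\gamma$.

Let $Q'$ be the square on the path of $p_R$ with side in $(\rho/100,\rho/50]$. Its side is larger than $d(p_R)/200$ and at most $\diam(R)/50$. So it belongs to the chain of $R$. Its side also lies between $s(Q)/4$ and $5s(Q)/\gamma$, and $\dist(Q',Q)\le\rho\le100s(Q')$. So it is one of the squares we took.

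The fences therefore cost $O(\opt/\gamma)=O(\sqrt\Lambda\,\opt)$. Lemma~\ref{lem:pointed} contributes the same amount. This proves Theorem~\ref{thm:convex}. \hfill\qed

\section{Hardness}\label{sec:hard}

In this section we prove the lower bounds.

\ThmHard*

We reduce from vertex cover in hypergraphs. Encoding a covering problem by short detours of a tour is a familiar idea, see~\cite{SS,EFS}. The difficulty is that the detours must outweigh the curve from which they start, although convexity forces them to be very short. We overcome it by repeating the instance on many scales. A valley with slopes of order $\beta$ adds only $\beta^2$ to the mean square slope of a terrain. So a terrain of constant length has room for valleys on about $1/\beta^2$ scales.

\begin{lemma}[Reduction]\label{lem:reduction}
Let $H$ be a hypergraph with $N$ vertices and $M\ge1$ nonempty edges of size at most $k$, where $k\ge2$. Let $\tau$ be the size of a minimum vertex cover of $H$, and let $A\ge1$ be an integer. In time polynomial in $M\cdot(kAN)^{k^2A^2}$, we can construct a TSPN instance of convex polygons with at most $k$ vertices such that
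\[ c_0\,A\tau/N-2\ \le\ \opt\ \le\ 4+2A\tau/N . \]
Here $c_0>0$ is an absolute constant.
\end{lemma}

\subsection{Construction}

We use the parameters
\[\theta=\frac1{4k^2A},\qquad\beta=k\theta,\qquad J=4k^2A^2 .\]
They satisfy $J\theta=A$ and $J\beta^2=1/4$. Starting from $s_1=1$, we define
\[\rho_j=\frac{s_j}{6kN},\qquad s_{j+1}=\frac{\theta\rho_j}{100}.\]
For $j=1,\dots,J$, cut $[0,1]$ into intervals of length $s_j$, the \emph{valleys} of level $j$. Cut each valley into $2k$ equal \emph{pieces}. The length of a piece is an integer multiple of $s_{j+1}$.

\paragraph*{The terrain.}
We define piecewise linear functions $g_0,\dots,g_J$ on $[0,1]$, starting with $g_0=0$. The function $g_{j-1}$ will be linear on every valley of level $j$. We call such a valley \emph{active} if this slope has absolute value at most $1$.

On inactive valleys we put $g_j=g_{j-1}$. On an active valley we add to $g_{j-1}$ the continuous function that vanishes at both ends and has slope $\theta(i-k-\frac12)$ on the $i$-th piece, for $i=1,\dots,2k$. The added function is convex, its slopes are at most $\beta$ in absolute value, and its values lie in $[-\beta s_j/2,0]$.

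Put $g=g_J$. By induction, all slopes of all $g_j$ are at most $1+\beta\le2$ in absolute value. Summing the later changes gives
\begin{equation}\label{eq:tail}
0\le g_j-g\le s_{j+1}.
\end{equation}
On each valley the old slope is constant, and the added slope has mean zero. Hence $\int_0^1(g_j')^2\le j\beta^2\le1/4$. It follows that at least three quarters of the valleys of each level are active.

\paragraph*{The regions.}
Consider an active valley of level $j$. In the middle third of each of its pieces, choose $N$ abscissas at spacing $\rho_j$, and label them by the vertices of $H$. For each such abscissa $x$, the point $(x,\,g_j(x)+\theta\rho_j)$ is a \emph{site} of level $j$.

Take an edge of $H$ and assign its vertices to distinct pieces of the valley. This determines one site for each vertex of the edge. The convex hull of these sites is a region of level $j$. We create such a region for every active valley, every edge and every assignment.

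There are at most $J\cdot M(2k)^k/s_J=M\cdot(kAN)^{O(k^2A^2)}$ regions. All coordinates are rational with $O(J\log(kAN))$ bits. This gives the claimed running time.

\subsection{Correctness}

\begin{claim}\label{clm:height}
Let $(x,y)$ be a point in a region of level $j$. Let $\Delta$ be the distance from $x$ to the nearest abscissa of a site that defines this region. Then
\[\theta\rho_j+\theta\Delta/6\ \le\ y-g(x)\ \le\ s_j .\]
\end{claim}

\begin{proof}
The function $g_j$ is convex on the valley. The region lies below the chord across the valley, raised by $\theta\rho_j$. With~\eqref{eq:tail} this gives $y-g(x)\le\theta\rho_j+\beta s_j/2+s_{j+1}\le s_j$.

For the lower bound it suffices, by~\eqref{eq:tail}, to bound $y-g_j(x)$. If the region is a single site, there is nothing to show. Otherwise its lower boundary consists of the chords between consecutive sites. Let $a<b$ be the abscissas of two consecutive sites with $a\le x\le b$. Let $\lambda$ be the length of a piece.

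Some breakpoint $\xi\in(a,b)$ of $g_j$ has distance at least $(b-a)/6$ from both $a$ and $b$. Indeed, if $b-a\ge2\lambda$, take a breakpoint nearest to the midpoint. Otherwise take any breakpoint between $a$ and $b$. It has distance at least $\lambda/3$ from both, since sites lie in middle thirds.

The slope of $g_j$ increases by $\theta$ at every breakpoint of the valley. So the height of the chord above $g_j+\theta\rho_j$ is a sum of nonnegative tent functions, one for each breakpoint in $(a,b)$. The tent of $\xi$ equals
\[\theta\cdot\frac{(\min\{x,\xi\}-a)\,(b-\max\{x,\xi\})}{b-a}\ \ge\ \frac\theta6\min\{x-a,\,b-x\}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
For the upper bound, follow the graph of $g$ and return on a straight line. This has length less than $4$. Fix a minimum vertex cover, and make a vertical detour to every site whose label is in the cover. The resulting curve meets every region. By~\eqref{eq:tail}, a detour at level $j$ has length at most $4\theta\rho_j$, and there are at most $2k\tau/s_j$ of them. So all detours together have length at most $J\cdot\frac43\theta\tau/N\le2A\tau/N$.

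For the lower bound, let $B$ be the graph of $g$, and define clearance and cells with respect to $B$. As $g$ is $2$-Lipschitz, a point $(x,y)$ above the graph has clearance between $(y-g(x))/3$ and $y-g(x)$. Let $T$ be an optimal tour, joined to $B$ by a doubled segment. By Claim~\ref{clm:height}, we may assume $|T|\le\opt+2$.

Let $\mathcal C_j$ be the set of cells that contain a point of $T$ lying in a region of level $j$. By Claim~\ref{clm:height}, such a point has clearance between $\theta\rho_j/3>33s_{j+1}$ and $s_j$. The clearances within one cell differ by a factor less than $3$. Hence the sets $\mathcal C_1,\dots,\mathcal C_J$ are pairwise disjoint.

We say that a cell $Q\in\mathcal C_j$ \emph{marks} the sites of level $j$ within horizontal distance $4000\,s(Q)/\theta$ of $Q$. If $Q$ contains a point of a region of level $j$, then Claim~\ref{clm:height} gives
\[202\,s(Q)\ge(\theta\rho_j+\theta\Delta/6)/3 .\]
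This has two consequences. First, $\Delta\le4000\,s(Q)/\theta$, so every region of level $j$ has a marked site. Second, $s(Q)\ge\theta\rho_j/606$. The abscissas of the sites are at least $\rho_j$ apart, so $Q$ marks $O(s(Q)/(\theta\rho_j))$ sites.

Consider an active valley of level $j$. Each vertex of $H$ labels $2k$ sites in it. The vertices with fewer than $k$ unmarked sites form a vertex cover. Otherwise we could assign the vertices of an uncovered edge, one by one, to unmarked sites in distinct pieces. This would give a region without a marked site. So the valley has at least $k\tau$ marked sites.

There are at least $3/(4s_j)$ active valleys of level $j$. Hence
\[\sum_{Q\in\mathcal C_j}s(Q)=\Omega\Bigl(\theta\rho_j\cdot\frac{k\tau}{s_j}\Bigr)=\Omega(\theta\tau/N).\]
We sum over the $J$ levels and apply Lemma~\ref{lem:charge}. This yields $|T|=\Omega(J\theta\tau/N)=\Omega(A\tau/N)$.
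\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

\paragraph*{Polygons with few vertices.}
Dinur, Guruswami, Khot and Regev~\cite{DGKR} prove the following for all fixed $k\ge3$ and $\varepsilon>0$. Given a $k$-uniform hypergraph, it is NP-hard to distinguish $\tau\le(\frac1{k-1}+\varepsilon)N$ from $\tau\ge(1-\varepsilon)N$. Their hypergraphs have polynomially bounded vertex weights, which are removed by replicating vertices.

In particular, it is NP-hard to distinguish $\tau\le2N/k$ from $\tau\ge N/2$. We apply Lemma~\ref{lem:reduction} with $A=k$. For fixed $k$ this takes polynomial time. In the first case $\opt\le8$, and in the second case $\opt\ge c_0k/2-2$. This proves part~(a).

\paragraph*{General convex polygons.}
We use label cover in the following standard form, which follows from the PCP theorem and parallel repetition~\cite{ALMSS,Raz}, see also~\cite{Feige}. Given a 3SAT formula of size $\nu$ and a number $\eta\in(0,1/2)$, one can compute the following in time $\nu^{O(\log(1/\eta))}$:
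\begin{itemize}
\item a regular bipartite graph with sides $U$ and $V$,
\item a label set $\Sigma$ of size $\eta^{-O(1)}$,
\item a map $\pi_e\colon\Sigma\to\Sigma$ for every edge $e$.
\end{itemize}
A labeling satisfies the edge $e=uv$, with $u\in U$, if $\pi_e$ maps the label of $u$ to the label of $v$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies at most an $\eta$-fraction of them.

Let $G=\lceil\log_2\nu\rceil$ and $\eta=1/(200G^2)$. We build a hypergraph in the manner of Lund and Yannakakis~\cite{LY}. Its vertex set is $(U\cup V)\times\Sigma$, so $N=2|U||\Sigma|$. For every edge $e=uv$ and every $Z\subseteq\Sigma$, it has the nonempty hyperedge
\[\{(u,a):\pi_e(a)\in Z\}\ \cup\ \{(v,b):b\notin Z\}.\]
A labeling that satisfies all edges gives a vertex cover of size $N/|\Sigma|$.

Conversely, suppose there is a vertex cover of size at most $GN/|\Sigma|$. It assigns a list $L_z\subseteq\Sigma$ to every $z\in U\cup V$. Taking $Z=L_v$ shows that every edge $e=uv$ has a label $a\in L_u$ with $\pi_e(a)\in L_v$. On each side, at most a quarter of the lists have more than $8G$ labels. By regularity, at least half of the edges have two lists with at most $8G$ labels. Choosing labels at random from the lists satisfies an expected fraction of at least $1/(128G^2)>\eta$ of the edges. So the formula is satisfiable.

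We apply Lemma~\ref{lem:reduction} with $k=2|\Sigma|$ and $A=|\Sigma|$. If the formula is satisfiable, then $\opt\le6$. Otherwise $\opt\ge c_0G-2$. The numbers $|\Sigma|$, $\log N$ and $\log M$ are all $(\log\nu)^{O(1)}$. So the reduction takes time $2^{(\log\nu)^{O(1)}}$, and $\log n\le G^{C}$ for some constant $C$ and all large $\nu$. An approximation within $(\log n)^{1/(2C)}$ would therefore decide 3SAT in quasi-polynomial time. This proves part~(b). \hfill\qed

\end{document}
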